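\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\Span}{\text{\tt Span}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\epsilon}

\begin{document}

\begin{center}\Large\bf Bootstrap percolation on products of many cycles\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In bootstrap percolation with threshold two, a random set of occupied sites grows by adding every site with two occupied neighbors. On the grid $[m]^d$, the asymptotics of the critical probability are known when $d$ is fixed and when $d\gg\log m$. We determine them, up to a factor $1+o(1)$, in the whole remaining range, both on the grid and on the product of $d$ cycles. This solves a problem of Balogh, Bollob\'as, Duminil-Copin and Morris. The transition is always sharp, but the formula changes its form three times: when $d$ is of order $(\log m)^{1/2}$, $(\log m)^{2/3}$ and $\log m$. For $d\ll\log m$ we also treat products with one or two complete graphs.
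\end{abstract}

\section{Introduction}

Fix a finite graph and an integer {\it threshold\/} $\theta$. In {\it bootstrap percolation\/} \cite{CLR}, sites are initially occupied independently with probability $p$. Occupied sites stay occupied, and an empty site becomes occupied once $\theta$ of its neighbors are. We write $\Span$ for the event that no site remains empty, and define the {\it critical probability\/} by $\bP_{p_c}(\Span)=1/2$. Along a sequence of graphs, the transition is {\it sharp\/} if $\bP_{ap_c}(\Span)$ tends to $0$ for $a<1$ and to $1$ for $a>1$. In this paper $\theta=2$.

The basic examples are the grid $[m]^d$ and the product of cycles $\bZ_m^d$. For fixed $d\ge2$, Aizenman and Lebowitz \cite{AL} found the order of $p_c$ on the grid. Holroyd \cite{Hol} (for $d=2$) and Balogh, Bollob\'as, Duminil-Copin and Morris \cite{BBDM} (for all $d$) proved that
\begin{equation}\label{fixed}
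p_c\sim\left(\frac{\lambda(d,2)}{\log m}\right)^{d-1},
\end{equation}
where $\lambda(d,2)$ is an explicit constant, equal to $(d-1)/2+o(1)$ for large $d$. At the other extreme, Balogh and Bollob\'as \cite{BB} found the order of $p_c$ on the hypercube, and Balogh, Bollob\'as and Morris \cite{BBM} showed that, for $d\gg\log m$,
\begin{equation}\label{high}
p_c\sim 4\lambda_1\left(\frac m{m-1}\right)^2d^{-2}\,2^{-2\sqrt{d\log_2m}},\qquad\lambda_1=1.165\ldots
\end{equation}
Bridging the gap between these two formulas is one of the problems posed at the end of \cite{BBDM}, and to our knowledge it has remained open. Another problem from that list, concerning $\theta=d$, was recently solved by Koval and Peres \cite{KP}.

Products of complete graphs $K_n$ were studied in fixed dimension in \cite{GHPS,Sli}, and in high dimension, up to constant factors, in \cite{KMS}. Gravner and Sivakoff \cite{GS} considered products of a fixed number of cycles and complete graphs, and found that the relative size of the factors can decide the nature of the transition. They showed in particular that on $\bZ_m^d\times K_n$, with $\log m\sim\gamma\log n$, the right side of (\ref{fixed}) is simply divided by $n$. Here we let the number of cycles grow, and close the gap between (\ref{fixed}) and (\ref{high}).

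We need some notation. Let $\ell$ be the function on $[1,\infty)$ that agrees with $\log$ at integers and is linear between them. Define $L=L(m,d)>1$ by
\begin{equation}\label{L}
\int_1^L\big(\ell(L)-\ell(a)\big)\,da=\frac{2\log m}d,
\end{equation}
so that $L\sim2d^{-1}\log m$ when $d\ll\log m$. For integers $b\ge1$, let $q_b=(b/(b+1))^2$ and let $\lambda_b$ be the smallest positive zero of $\sum_{j\ge0}q_b^{\binom j2}(-z)^j/j!$. For $x>0$, let $\zeta(x)=\sup_{v>0}\zeta(x,v)$, where
$$
\zeta(x,v)=\frac{v\,e^{-y}}{(1+v)(1+2x+2xv)},\qquad y=2xv+\frac{2xv}{1+2x+2xv}.
$$
Finally, throw $Md$ balls one by one into $d$ urns, uniformly at random. Let $b_u$ be the number of balls in the urn that receives the $u$th ball, just after it does so. Put $I=\sum_{u<u'}(b_u-b_{u'})_+$ and
\begin{equation}\label{phi}
Z_{M,d}(\beta)=\bE\big[e^{-\beta I/(2d)};\text{ each urn gets $M$ balls}\big],\qquad
\phi(\beta)=\lim_{M\to\infty}\lim_{d\to\infty}\frac{-2\log Z_{M,d}(\beta)}{Md}.
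\end{equation}
We will see that $\phi$ exists and increases continuously from $0$ to $2$. We write $\{a\}=a-\lfloor a\rfloor$.

\begin{theorem}\label{main}
Consider bootstrap percolation with $\theta=2$ on $[m]^d$ or on $\bZ_m^d$, and let $d\to\infty$.
\begin{itemize}
\item If $d\asymp\log m$, then
\begin{equation}\label{mainA}
p_c\sim\frac1{2d^2}\exp\left(-d\,\ell(L)+\frac{3\ell(L)}{L-1}+\frac1{L-1}\int_1^L\log\frac{\lfloor a\rfloor^2\lambda_{\lfloor a\rfloor}}{(1-\{a\})^2}\,da\right).
\end{equation}
\item If $d\ll\log m$, then
\begin{equation}\label{mainB}
p_c\sim\frac Le\,\exp\left(-d\,\ell(L)+\int_0^1\Big[\phi\Big(\frac d{s^2L^2}\Big)+\log\zeta\Big(\frac d{sL}\Big)\Big]\,ds\right).
\end{equation}
\end{itemize}
In both cases the transition is sharp.
\end{theorem}

Together with (\ref{fixed}) and (\ref{high}), this gives the asymptotics of $p_c$ along every sequence of grids $[m]^d$ with $d\ge2$ and $m^d\to\infty$. Letting $L\downarrow1$ in (\ref{mainA}) formally recovers (\ref{high}) for large $m$. We have no closed form for $\phi$, but it is only needed when $d\asymp(\log m)^{2/3}$.

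\begin{theorem}\label{closed}
In the setting of Theorem~\ref{main},
$$
p_c\sim\begin{cases}
e^{-1}L^{1-d}&\text{if }1\ll d\ll(\log m)^{1/2},\\[2pt]
(4e^4d^2)^{-1}L^{3-d}&\text{if }(\log m)^{1/2}\ll d\ll(\log m)^{2/3},\\[2pt]
(4e^2d^2)^{-1}L^3e^{-d\ell(L)}&\text{if }(\log m)^{2/3}\ll d\ll\log m.
\end{cases}
$$
In the first two cases, $L$ may be replaced by the larger root of $L-\log(\sqrt{2\pi}L)=2d^{-1}\log m$. In particular, $p_c\sim((d-1)/(2\log m))^{d-1}$ when $1\ll d\ll(\log m/\log\log m)^{1/2}$.
\end{theorem}

The relation found in \cite{GS} persists throughout the range of (\ref{mainB}).

\begin{theorem}\label{product}
Let $\theta=2$, $1\ll d\ll\log m$ and $j\in\{1,2\}$, and let $n\ge2$ vary arbitrarily. On $\bZ_m^d\times K_n^j$ the transition is sharp, and $p_c$ is asymptotic to $n^{-j}$ times the right side of (\ref{mainB}).
\end{theorem}

Informally, spanning is caused by a droplet that grows from one site to a near-cube of side about $L$, gaining two layers from each occupied site it absorbs. It absorbs on the order of $\log m$ sites, so we must count the possible sets of sites up to a factor $e^{o(\log m)}$. A set can usually be absorbed in very many orders, and $\lambda_b$ and $\zeta$ account for this. The two layers are typically on the same face when $L\gg d$, and on different faces when $L\ll d$; the function $\zeta$ describes the mixture. When $L\ll\sqrt d$, the droplet must grow by a layer in nearly every direction before it starts the next layer, and $\phi$ measures the entropy lost to this rigidity.

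Section~\ref{prelim} treats the counting problems behind $\lambda_b$, $\zeta$ and $\phi$, and Section~\ref{single} gives estimates for one droplet. The two bounds on $p_c$ are proved in Sections~\ref{suff} and~\ref{nec}, and the theorems in Section~\ref{proofs}. The merging of boxes comes from \cite{AL,BB,Hol}. The focus on sequentially spanning sets, and the constant $\lambda_1$, come from \cite{BB,BBM}.

\section{Preliminary results}\label{prelim}

Throughout, $C$ and $c$ denote large and small positive constants, which may change from line to line and may depend on parameters that have been fixed.

\subsection{A parking problem}

For $v_{-1}\le v_0\le\dots\le v_{K-1}$, let $\Pi(v_{-1};v_0,\dots,v_{K-1})$ be the volume of the Pitman--Stanley polytope \cite{PS}
$$
\{U\in\mathbb R^K:\ v_{-1}<U_0<\dots<U_{K-1},\ U_j\le v_j\text{ for all }j\}.
$$
Splitting according to the interval $(v_{\sigma_j-1},v_{\sigma_j}]$ that contains $U_j$ gives
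\begin{equation}\label{PS}
\Pi(v_{-1};v_0,\dots,v_{K-1})=\sum_\sigma\frac{\prod_j(v_{\sigma_j}-v_{\sigma_j-1})}{\prod_s\xi_s!},\qquad\xi_s=\#\{j:\sigma_j=s\},
\end{equation}
where $\sigma$ runs over nondecreasing sequences with $0\le\sigma_j\le j$. If all increments are $1$, this counts parking functions divided by $K!$, and equals $(K+1)^{K-1}/K!$. Put
$$
\pi_K(q)=q^{\binom K2}\Pi(0;1,q^{-1},\dots,q^{1-K}),\qquad\rho_K(q)=q^{\binom K2}\Pi(q;1,q^{-1},\dots,q^{1-K}).
$$

\begin{lemma}\label{parking}
We have $\lambda_b\sim b/(2e)$ as $b\to\infty$, and $\pi_K(q_b)\le\lambda_b^{-K}e^{o(K)}$ as $K/b\to\infty$. For every $\eps>0$ there is a $Q$ such that $\rho_Q(q_b)\ge(e^{-\eps}/\lambda_b)^Q$ for all $b\ge1$.
\end{lemma}

\begin{proof}
Let $q=q_b$, and let the $U_j$ be independent and uniform on $[0,q^{-j}]$. Then $\pi_K=\bP(U_0<\dots<U_{K-1})$ and $\rho_K=\bP(q<U_0<\dots<U_{K-1})$. By scaling, $\pi$ is submultiplicative and $\rho$ is supermultiplicative. For $0<r\le1$, take expectations in the telescoping identity
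$$
1_{\{r<U_0<\dots<U_{K-1}\}}=\sum_{j=0}^K(-1)^j\,1_{\{r\ge U_0\ge\dots\ge U_{j-1}\}}1_{\{U_j<\dots<U_{K-1}\}}.
$$
With $E(z)=\sum_jq^{\binom j2}(-z)^j/j!$, the choices $r=1$ and $r=q$ give
$$
\sum_K\pi_Kz^K=1/E(z),\qquad\sum_K\rho_Kz^K=E(qz)/E(z).
$$
(The first is the identity used in \cite{Rob,Sta} to count acyclic digraphs.) As $\pi_K\ge\rho_K\ge(1-q)^K$, the first series has a finite radius of convergence, which is $\lambda_b$ by Pringsheim's theorem. Thus $E(q\lambda_b)\ne0$, and the second series has the same radius. By Fekete's lemma, $\rho_K\le\lambda_b^{-K}\le\pi_K$, and both $K$th roots converge to $1/\lambda_b$. Moreover, (\ref{PS}) gives
$$
q^{\binom K2}(1-q)^K\frac{(K+1)^{K-1}}{K!}\le\rho_K\le\pi_K\le\frac{(1+K(1-q))^K}{K!}\le\big(e(1-q)\big)^Ke^{1/(1-q)}.
$$
As $1-q_b\sim2/b$, these bounds prove all three claims for large $b$. The convergence of the roots covers the finitely many other $b$; for the last claim we replace $Q$ by a large multiple.
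\end{proof}

\subsection{A family of trees}

A {\it plan\/} is a finite rooted plane tree whose vertices have type $1$ or $2$. A vertex of type $i$ has $i$ {\it slots}. Each of its children either occupies one of the slots or is {\it free}, and a slot holds at most one child. A child in a slot has weight $1$ or $2x$, and a free child has weight $4x$ or $4x^2$, according as its type is $1$ or $2$. The weight of the plan is the product of these weights, divided by $\xi!$ for each vertex with $\xi$ children. Let $\tau_Q(x)$ be the total weight of plans with $Q$ vertices and a root of type $2$.

Given $x$ and $v$, put $\psi_1=v/(1+2x+2xv)$ and $\psi_2=(1+v)\psi_1$. Then
\begin{equation}\label{psi}
\psi_1+2x\psi_2=v,\qquad4x\psi_1+4x^2\psi_2=y,\qquad\psi_i=\zeta(x,v)\,e^y(1+v)^i.
\end{equation}

\begin{lemma}\label{trees}
The function $\zeta$ is continuous and decreasing, $\zeta(0+)=1$, and $\zeta(x)\sim1/(4ex^2)$ as $x\to\infty$. For every $\eps>0$ one can choose $v(x)\asymp1/(1+x)$ with $\zeta(x,v(x))\ge e^{-\eps}\zeta(x)$. Also, $\limsup_Q\tau_Q(x)^{1/Q}\ge1/\zeta(x)$.
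\end{lemma}

\begin{proof}
The function $\zeta(x,v)$ decreases in $x$, and is at most $\min(1,\frac v{2x}e^{-2xv})\le\min(1,\frac1{4ex^2})$. These bounds are approached with a large fixed $v$ as $x\to0$, and with $v=1/(2x)$ as $x\to\infty$. For $x$ in a compact subset of $(0,\infty)$, the supremum is attained in a compact range of $v$. This proves the first two sentences.

The generating functions $A_i(z)$ of plans with a root of type $i$ satisfy
$$
A_i=z\,e^{4xA_1+4x^2A_2}(1+A_1+2xA_2)^i.
$$
If $z>0$ and $A_2(z)<\infty$, put $v=A_1+2xA_2$. Then $A_i=\psi_i$, and so $z=\zeta(x,v)\le\zeta(x)$.
\end{proof}

\subsection{An urn problem}

We record the urns chosen by the balls as a {\it word\/} in the alphabet $[d]$, and call $b_u$ the {\it level\/} of its $u$th letter. A word is {\it $M$-complete\/} if each letter occurs exactly $M$ times. Put $\bar b_u=\lceil u/d\rceil$ and
$$
D_j(u)=\min(u,jd)-\#\{u'\le u:b_{u'}\le j\}\ge0.
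$$
In a complete word, $\inv_j=\sum_uD_j(u)$ is the number of pairs $u<u'$ with $b_{u'}\le j<b_u$. Hence $I=\sum_j\inv_j=\sum_uu(\bar b_u-b_u)$.

Fix a set $J$ of levels, the {\it cuts}. From a complete word $w$, form $w'$ by listing first the letters with level at most the first cut, then those with level between the first and second cuts, and so on, keeping the order within each class. Then $w'$ is a concatenation of complete words. No $\inv_j$ has increased, and $\inv_j(w')=0$ for $j\in J$. The word $w$ is determined by $w'$ and the binary sequences $(1_{\{b_u>j\}})_u$, $j\in J$. Binary sequences of given composition are encoded by partitions of their number of inversions, and $\prod_{i\ge1}(1-e^{-\gamma i})^{-1}\le e^{2/\gamma}$. So, for any $\gamma_j>0$,
\begin{equation}\label{sort}
\sum_we^{-\sum_j\gamma_j\inv_j(w)}\le\exp\Big(\sum_{j\in J}2/\gamma_j\Big)\sum_{w'}e^{-\sum_j\gamma_j\inv_j(w')}.
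\end{equation}

\begin{lemma}\label{urn}
The inner limit $\phi_M(\beta)$ in (\ref{phi}) exists, uniformly for bounded $\beta$, and $\phi=\lim\phi_M=\inf\phi_M$. The function $\phi$ is continuous and nondecreasing on $[0,\infty)$, with $\phi(0)=0$ and $\phi(\infty)=2$. Along powers of two, $\phi_M\to\phi$ uniformly for bounded $\beta$.
\end{lemma}

\begin{proof}
On $M$-complete words, $I/d=c_Md-M\Sigma+O(1)$, where $c_M$ is a constant and $\Sigma=\sum_uub_u/(Md+1)$. A uniform complete word on $d_1+d_2$ letters is a uniform shuffle of independent complete words on $d_1$ and on $d_2$ letters. Shuffling preserves the level of each letter and the expectation of its normalized position $u/(Md+1)$. By Jensen's inequality, $\bE(e^{\beta M\Sigma/2}\mid\text{$M$-complete})$ is therefore supermultiplicative in $d$. Fekete's lemma and Stirling's formula now show that $\phi_M$ exists. As $0\le I\le M^3d^2$, the convergence is locally uniform, and $\phi_M$ is continuous, concave and nondecreasing.

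Concatenation shows that $M\phi_M$ is subadditive in $M$. So $\phi=\inf\phi_M$, which is concave, nondecreasing and upper semicontinuous, hence continuous. Dini's theorem gives the uniformity. Finally, $\phi_M(0)=\frac2M\log(M!e^M/M^M)\to0$ and $\phi\le\phi_1=2$, while (\ref{sort}) with a cut at every level gives $\phi(\beta)\ge2-8/\beta$.
\end{proof}

\subsection{The critical scale}

From now on $d\to\infty$ and $d=O(\log m)$, so $L-1\ge c$ and $dL\asymp\log m$. By passing to subsequences, we may assume that $L$ is bounded or tends to infinity, and similarly for its ratio to any given function of $d$. Fix an even integer $T=2k$ with
$$
d(L-1)-T\sim Ld^{1/3}.
$$
Then $k\asymp dL\asymp\log m$. We write $A\lesssim B$ if $A\le e^{o(k)}B$, and $A\approx B$ if also $B\lesssim A$. Let
$$
a(u)=1+u/d,\qquad\bar V_u=e^{d\,\ell(a(u))},\qquad F_u=e^{(d-1)\ell(a(u))},
$$
and define
$$
\begin{aligned}
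\chi(a)&=(1-\{a\})^2,&\Lambda(a)&=\chi(a)\cdot2d^2/(\lfloor a\rfloor^2\lambda_{\lfloor a\rfloor})&&\text{if $L$ is bounded},\\
\chi(a)&=e^{-\phi(d/a^2)},&\Lambda(a)&=\chi(a)/(a\,\zeta(d/a))&&\text{if $L\to\infty$}.
\end{aligned}
$$
By Lemmas~\ref{parking} and~\ref{trees},
\begin{equation}\label{match}
\frac{2d^2}{\lfloor a\rfloor^2\lambda_{\lfloor a\rfloor}}\cdot a\,\zeta(d/a)\asymp1\ \text{ for $a\le d$, and this product tends to $1$ if }1\ll a\ll d.
\end{equation}
Let $\mu$ be the average of $\log\Lambda$ over $[1,L]$, and put
$$
N=\prod_{t=0}^{k-1}\bar V_{2t}\,\Lambda(a(2t)),\qquad p_*=\exp\Big(-d\,\ell(L)+\frac{3\ell(L)}{L-1}-\mu\Big).
$$
Our goal is to show that $p_c\sim p_*$.

\begin{lemma}\label{scale}
We have $-\log(p_*F_T)\asymp d^{1/3}$ and $m^dp_*^{k+1}N\approx1$.
\end{lemma}

\begin{proof}
Let $L'=a(T)$, so that $L-L'\sim Ld^{-2/3}$. Both $\mu$ and the average of $\log\Lambda$ over $[L',L]$ are $-\log L+O(\log d)$. Hence $\log(p_*F_T)=-(d-1)(\ell(L)-\ell(L'))+O(\log d)$, which is the first claim. By the trapezoid rule,
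$$
\log N=\frac{d^2}2\int_1^{L'}\ell(a)\,da-\frac d2\ell(L)+k\mu+o(k),
$$
while
$$
(k+1)\log p_*=-\frac{d^2}2(L'-1)\ell(L)-d\,\ell(L)+\frac{3d}2\ell(L)-k\mu+o(k).
$$
Add these to $d\log m$, as given by (\ref{L}). Up to $o(k)$, the sum is $\frac{d^2}2\int_{L'}^L(\ell(L)-\ell(a))\,da=O(Ld^{2/3})$, which is also $o(k)$.
\end{proof}

\subsection{Nearly balanced words}

A word describes a growing box: the $u$th letter increases the corresponding side from $b_u$ to $b_u+1$. Put $h_b=\log(1+1/b)$ and $g_j=h_j-h_{j+1}\sim j^{-2}$, and note that $g_j\ge(j+1)^{-2}$. The volume after $u$ letters is $V_u=\exp\sum_{u'\le u}h_{b_{u'}}$, and its {\it deficit\/} is
$$
\delta_u=\log(\bar V_u/V_u)=\sum_{u'\le u}(h_{\bar b_{u'}}-h_{b_{u'}})=\sum_jg_jD_j(u)\ge0.
$$
Fix $t_0$ and $t_1\le T$ such that $t_0$ and $T-t_1$ are $O(k/\log^2d)$. For a word of length $t_1$, let $\cD=\frac12\sum_{u=t_0}^{t_1}\delta_u$ and $D_j^*=\max_{t_0\le u\le t_1}D_j(u)$.

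\begin{lemma}\label{regular}
We have $\sum_jg_j(D_j^*)^2\le C\cD$ and, with sums over $t_0<u\le t_1$,
$$
\sum_u|h_{b_u}-h_{\bar b_u}|\le C\sqrt{\cD},\qquad\sum_u\min(|b_u-\bar b_u|,L)\le CL^{3/2}\sqrt{\cD}.
$$
\end{lemma}

\begin{proof}
As $D_j$ is $1$-Lipschitz and $D_j^*\le T$, we have $\sum_{u=t_0}^{t_1}D_j(u)\ge c(D_j^*)^2$. This is the first claim. Next, $D_j$ is nondecreasing up to time $jd$ and nonincreasing afterwards, and it changes at time $u$ exactly when $\min(b_u,\bar b_u)\le j<\max(b_u,\bar b_u)$. So the two sums are at most $2\sum_jg_jD_j^*$ and $2\sum_{j\le2L+1}D_j^*$. Apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{wordsum}
Fix the first $t_0$ letters, and choose the others independently and uniformly. For any constant $C_0$,
$$
\bE\big[e^{-\cD};\ \cD\le C_0k\log d\big]\lesssim\prod_{t<k}\chi(a(2t)).
$$
\end{lemma}

\begin{proof}
If $L\gg\sqrt d$, the right side is $\approx1$ and there is nothing to prove.

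Suppose $L\le d^{0.4}$. By Lemma~\ref{regular}, only $o(k/\log d)$ positions have $b_u\ne\bar b_u$. The positions with $b_u=\bar b_u=b$ carry distinct letters, for each $b$. So the number of words in question is $\lesssim\prod_{u<T}d(1-\{u/d\})$. This suffices if $L$ is bounded. If $L\to\infty$, the product is $\approx d^Te^{-2k}$, which suffices as $\phi\le2$.

It remains to consider $d^{0.4}<L=O(\sqrt d)$. Fix $M$, let $B_0=\lceil t_0/d\rceil$, and let $B\le t_1/d$ be maximal with $M\mid B-B_0$. Discard the letters after time $Bd$. By Lemma~\ref{regular}, the number of remaining letters with level above $B$ is $D_B(Bd)=O(L\sqrt{k\log d})=o(k/\log d)$. Delete them, and append the letters needed to make the word $B$-complete. Then move the letters of level at most $B_0$ to the front, in order of level.

These operations decrease no $V_u$, and together they are $e^{o(k)}$-to-one. The new word has $\delta_u=0$ for $u\le B_0d$, so it satisfies $\frac12\sum_jg_j\inv_j\le\cD$. Apply (\ref{sort}) with cuts at $B_0,B_0+M,\dots$. Its prefactor is at most $e^{CL^3/M}\le e^{Ck/M}$, with $C$ independent of $M$. After normalization, the levels in $(b-M,b]$ contribute at most
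$$
Z_{M,d}(d/b^2)\le\exp\big(-\tfrac12Md\,(\phi(d/b^2)-o(1))\big).
$$
This is uniform in $b$, by Lemma~\ref{urn} and monotonicity in $\beta$. Multiply over $b$ and let $M\to\infty$.
\end{proof}

\section{Single droplets}\label{single}

A {\it box\/} $R\subset\bZ^d$ is a product of intervals. Its sides $r_1,\dots,r_d$ count sites, and its {\it dimension\/} is $\dim R=\sum_i(r_i-1)$. It is {\it balanced\/} if its sides differ by at most one. A box grows by {\it layers}, each of which advances one of its $2d$ faces by one unit. The {\it hull\/} of a set is the smallest box containing it. Two occupied boxes at graph distance at most $2$ fill their hull, whose dimension exceeds the sum of theirs by at most $2$.

By concavity of $\ell$, a box of dimension $u$ has volume at most $\bar V_u$, and the product of any $d-1$ of its sides is at most $\exp((d-1)\ell(1+\frac u{d-1}))\le eF_u$. Therefore
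\begin{equation}\label{boundary}
\#\{z:\ 1\le\dist(z,R)\le2\}\le9d^2F_{\dim R}.
\end{equation}
A site at distance $2$ from $R$ adds two layers. It {\it uses\/} either one face, which it advances twice, or two faces in different directions. The number of sites that use given faces is $|R|/r_i$ or $|R|/(r_ir_j)$, respectively.

A {\it chain\/} is a sequence $z_0=0,z_1,z_2,\dots$ in which each $z_t$ is at distance $2$ from the hull $R_{t-1}$ of its predecessors. Let $\cX$ be the family of sets $\{z_0,\dots,z_k\}$ that arise from chains with $R_k$ balanced.

\begin{lemma}\label{count}
We have $|\cX|\gtrsim N$.
\end{lemma}

\begin{proof}
The {\it birth time\/} of $z_t$ is the least $s$ with $\dist(z_t,R_s)\le2$. Call a chain {\it ordered\/} if its birth times are nondecreasing, and give it weight $1/\prod_s\xi_s!$, where $\xi_s$ sites are born at time $s$. This is the probability of obtaining the chain from its underlying set by repeatedly choosing uniformly among the unused sites that were born first. So the ordered chains with a given underlying set have total weight at most $1$.

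A segment $z_{s+1},\dots,z_{s'}$ is {\it fresh\/} if none of its sites is born before time $s$. A concatenation of fresh ordered segments is ordered, and their weights multiply. We aim for a weight of $\bar V_u\Lambda(a(u))$ for the step taken at dimension $u$. All our boxes will have volume of order $\bar V_u$.

For any two directions, equal or not, at least $|R|/\max_ir_i^3$ sites form a fresh one-step segment that adds layers in these directions. Indeed, take a face advanced by the previous step. Use this face if its direction is one of the two, and otherwise place the site in its newest layer. Such a {\it forced\/} step misses our aim by a factor at most $(d\,a(u))^C$.

Fix $\eps>0$. We grow through the following three ranges, stopping at dimension $T$, with an average loss per step that vanishes as $\eps\to0$. Whatever is left over at the end of a range, or at the end of the chain, is filled by forced steps that keep the box balanced. Their total cost is $e^{o(k)}$, as they number $O(d)$ at the end of the stages in Range 1, and $O(d^{1.1})$ later.

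\medskip\noindent{\it Range 1: $a\le\eps d$.} Choose $Q$ as in Lemma~\ref{parking}, $\beta_0$ with $\phi(\beta_0)>2-\eps$, and $M$ with $\phi_M\le\phi+\eps$ on $[0,\beta_0]$. The directions of the layers will spell a word. While $a\le\sqrt{d/\beta_0}$, it consists of $1$-complete words ({\it rounds}), of which the last is truncated if $T$ is reached. Afterwards it consists of $M$-complete words ({\it stages}).

Divide the steps into groups of $Q$. Call a group {\it good\/} if its $2Q$ letters and the two preceding letters are all different and lie in one round or stage. In the other groups use forced steps. In a good group, fix one of the $4^Q$ choices of faces. Let $v_j$ be the volume after $j$ of its steps, and let $v_{-1}$ be the volume before the preceding step. For a step with letters of levels $b'$ and $b''$, the number of possible sites born at the box of volume $v_s$ is $(v_s-v_{s-1})/(b'b'')$. By (\ref{PS}), the fresh ordered segments for this group have total weight
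$$
4^Q\,\Pi(v_{-1};v_0,\dots,v_{Q-1})\prod_ub_u^{-1}=(1+o(1))\,(4/b^2)^Q\rho_Q(q_b)\prod_{j=0}^{Q-1}v_j,
$$
where $b$ is the side at the start of the round or stage. The formula is exact in a round. In a stage we have used that $b\to\infty$ and that all levels are $b+O(1)$.

Now sum over words. Rounds have no deficit, and offer $d(1-\{u/d\})$ choices after $u$ letters. In a stage, with $\beta=d/b^2\le\beta_0$, the deficits at the beginnings of the steps add up to $\beta I/(2d)+o(d)$. So its words contribute $d^{Md}Z_{M,d}(\beta)e^{o(d)}$.

We must check that few groups are bad. Exchanging two letters in a stage changes $I$ by at most $2M^3d$, and so changes $e^{-\beta I/(2d)}$ by a bounded factor. If positions $u$ and $u'$ carry the same letter, exchange the letter at $u'$ with that at any position other than $u$. Each word is obtained at most $M$ times in this way. Hence the words with equal letters at $u$ and $u'$ make up a fraction $O(1/d)$ of $Z_{M,d}(\beta)$. By Markov's inequality, half of $Z_{M,d}(\beta)$ comes from words with $O(1)$ bad groups. Rounds also have $O(1)$ bad groups each, so the cost of bad groups is negligible.

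Each step arises from at most two orders of its letters. Thus the average weight per step is at least $e^{-O(\eps)}\bar V_u\chi(a)\cdot2d^2/(b^2\lambda_b)$. By (\ref{match}), this meets our aim.

\medskip\noindent{\it Range 2: $\eps d\le a\le d/\eps$.} Now let $M\sim d^{0.1}$ be even. We turn a cube of odd side $b$ into a cube of side $b+M$, and repeat. Put $x=d/b$. By Lemma~\ref{trees} and compactness, there is a $Q$, bounded uniformly in $x$, with $4x^2\tau_Q(x)\ge(e^{-\eps}/\zeta(x))^Q$.

We realize a plan with $Q$ vertices as a fresh ordered segment, taking the vertices in breadth-first order. A vertex of type $i$ is a site that uses $i$ faces, and these faces are its slots. A child in a slot uses that face again. A free child lies in one of the two layers added by its parent, and the root is treated as a free child of the step preceding the segment. All other faces that are used have {\it new\/} directions, different from each other and from those of the preceding step. Each site is born at its parent's step, and stays at distance $2$ until its turn.

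While all sides lie in $[b,b+M]$, the volume is $(1+o(1))\bar V_u$, as $dM^2/b^2\to0$. Given its new faces, the number of sites for a vertex is then $(1+o(1))\bar V_u/b$ times $1$ or $1/b$ for a child in a slot, and times $2/b$ or $2/b^2$ for a free child. The numbers of choices of new faces are asymptotically $1$, $2d$, $2d$ and $2d^2$, respectively. The products are the weights in a plan, so we obtain $(1+o(1))e^{-\eps}\bar V_u/(b\zeta(x))$ per step.

Use $\lfloor(1-M^{-1/3})Md/(2Q)\rfloor$ plans in succession. If the new directions are chosen uniformly, a plan adds at most $2Q$ layers in a given direction, and at most $2Q/(d-2)$ in conditional expectation. By Chernoff's bound, with probability $1-o(1)$ no direction receives more than $M$ layers. Keep only such choices, and complete the cube by $O(M^{2/3}d)$ forced steps, at a cost $e^{o(Md)}$.

\medskip\noindent{\it Range 3: $a\ge d/\eps$.} Starting from a cube, advance the $d$ positive faces in cyclic order, each by two layers. Every step has at least $(1-o(1))\bar V_u/a\ge(1-o(1))\zeta(\eps)\bar V_u\Lambda(a)$ choices. We do not need these steps to be fresh, and we take the leftover steps on positive faces too. Indeed, $R_k$ then determines all boxes in this range, and $z_t$ is the only point of the set in $R_t\setminus R_{t-1}$. So different choices give different sets.
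\end{proof}

We turn to upper bounds. Assume $p_*/2\le p\le p_*$, and put $f_u=\sqrt{pF_u}$. A box $S$ is {\it internally spanned\/} if its own initially occupied sites fill it. Let $P(S)$ be the probability of this, and let $P_t$ be the sum of $P(S)$ over boxes of dimension $t$, up to translation.

We call $S$ a {\it piece\/} for $R$ if $S\not\subset R$, $\dim S\le\dim R$ and $\dist(S,R)\le2$. A piece is {\it regular\/} if it is a single site at distance $2$, and is a {\it defect\/} otherwise. Put $t_*=\lceil k/\log^2d\rceil$ and $\eta=\exp(-d^{0.95})$.

\begin{lemma}\label{merge}
There is a constant $A$ such that the following hold with $\kappa=Ad$, for every box $R$ of dimension $t\le T$ and every $n\ge1$.
\begin{enumerate}
\item[(1)] $P_t\le p\prod_{u<t}\kappa f_u$.
\item[(2)] The sum of $P(S)$ over pieces that add at least $n$ layers to $R$ is at most $(\kappa f_t)^n$.
\item[(3)] If $t_*\le t\le T-t_*$, the same sum over defects is at most $(\eta f_t)^n$.
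\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{scale}, $\kappa f_T\le1$. Let $j\le t$, and suppose that (1) holds for $j$. A piece of dimension $j$ has at most $2^j$ sites, one of which is at distance $1$ or $2$ from $R$. Also, $f_u\le e^{-c\min(t,d)}f_t$ for $u\le t/2$, which covers at least half of the indices $u<j$. By (\ref{boundary}), the sum of $P(S)$ over pieces of dimension $j$ is at most
\begin{equation}\label{pieces}
9d^2F_t\,2^jP_j\le9A^{-2}(\kappa f_t)^{j+2}\big(2e^{-c\min(t,d)}\big)^j.
\end{equation}
Such a piece adds between $1$ and $j+2$ layers. Choose $A$ so that $9A^{-2}\sum_j(j+2)(2e^{-c\min(j,d)})^j\le1$ for all large $d$.

An internally spanned box with more than one site is the hull of two proper sub-boxes at distance at most $2$ that are internally spanned by disjoint sets \cite{BB,Hol}. One of them is a piece for the other. So (1) follows by induction from (\ref{pieces}) and the van den Berg--Kesten inequality \cite{BK}. Summing (\ref{pieces}) over $j\ge n-2$ gives (2).

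In the range of (3), both $f_t$ and $e^{-c\min(t,d)}$ are at most $\exp(-cd/\log^2d)$. A defect with $j=0$ adds one layer, and these contribute at most $9d^2f_t^2\le\eta f_t/2$. All others have $j\ge\max(1,n-2)\ge n/3$, so by (\ref{pieces}) they contribute at most $(\eta f_t)^n/2$.
\end{proof}

\section{Spanning: sufficient condition}\label{suff}

Fix $\eps\in(0,1)$. As $k\asymp\log m$, we can choose $\gamma\in(0,1/2)$ with $m^\gamma\le(1+\eps)^{k/2}$. Let $m'=\lfloor m^{1-\gamma}\rfloor$, and consider the slab $B=[m']\times[m]^{d-1}$.

\begin{lemma}\label{second}
At density $p=(1+\eps)p_*$, with probability $1-o(1)$ the slab $B$ contains an occupied translate of a member of $\cX$.
\end{lemma}

\begin{proof}
Let $Y$ count the occupied translates, each with its root (the image of $z_0$) marked. By Lemmas~\ref{scale} and~\ref{count}, $\bE Y\gtrsim(1+\eps)^{k/2}$.

Fix a translate $X$ and a nonempty $U\subset X$, and let $j=k+1-|U|$. We count the translates $X'$ with $X'\cap X=U$. Starting at its root, absorb the points of $X'$ one by one, always taking a point within distance $2$ of the current hull, and preferring points of $U$. This never gets stuck. Each step is at distance exactly $2$, since the final dimension is $2k$. Let $w=9d^2F_T$. By (\ref{boundary}), each step has at most $w$ choices.

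If the root is in $U$, there are at most $(k+1)w^j$ sets $X'$. Otherwise, let $i\le k$ points precede the first point of $U$. Up to translation, these points and that first point can be chosen in at most $w^i$ ways. Specifying which point of $U$ comes first fixes the translation. This gives at most $k(k+1)w^j$ sets. Since $pw\to0$,
$$
\sum_{X':X'\cap X\ne\emptyset}p^{|X'\setminus X|}\le(k+1)^2(1+pw)^{k+1}=e^{o(k)}.
$$
Thus $\operatorname{Var}Y\lesssim\bE Y$, and Chebyshev's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{continue}
Occupy a balanced box of dimension $T$ in $B$, and occupy the other sites with density $\eps p_*$. With probability $e^{-o(k)}$, a cube of side $m'$ in $B$ becomes occupied.
\end{lemma}

\begin{proof}
Repeatedly add a layer in the direction of a shortest side. The layer added at dimension $u$ has at least $F_u$ sites, and one occupied site in it is enough. So the probability is at least $\prod_{u\ge T}(1-\exp(-\eps p_*F_u))$. For $u'\ge u$ we have $F_{u'}/F_u\ge(a(u')/a(u))^{cd}$. By Lemma~\ref{scale}, $O(Ld^{1/3})$ factors have $\eps p_*F_u\le1$, and each of them is at least $e^{-Cd^{1/3}}$. The product of the others is $e^{-O(L)}$.
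\end{proof}

\begin{lemma}\label{super}
On $[m]^d$, $\bP_{(1+3\eps)p_*}(\Span)\to1$.
\end{lemma}

\begin{proof}
Use three independent configurations, with densities $(1+\eps)p_*$, $\eps p_*$ and $\eps p_*$. The grid contains $\lfloor m^\gamma\rfloor\ge e^{ck}$ disjoint copies of $B$. By the last two lemmas, the first two configurations fill a cube of side $m'$ in each copy with probability $e^{-o(k)}$, independently. With high probability this happens in some copy. At most $dm$ further layers are needed, each with at least $(m')^{d-1}$ sites. As $p_*\ge(CL)^{-d}$ and $L=O(\log m)$, with high probability the third configuration meets them all.
\end{proof}

\section{Spanning: necessary condition}\label{nec}

In this section the graph is $\bZ_m^d$ and $p_*/2\le p\le p_*$. We show that $\bP_p(\Span)\lesssim m^dp^{k+1}N$. It is convenient to distribute the last factors over layers. Put $\nu_0=f_0$ and
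$$
\nu_u=\big(p\,\bar V_{u-1/2}\,\Lambda(a(u))\big)^{1/2}\qquad(1\le u<T).
$$
Unless $d\mid u$, we have $\bar V_{u-1/2}\bar V_{u+1/2}=\bar V_u^2$. Hence
\begin{equation}\label{nu}
\prod_{u<T}\nu_u\approx p^kN,\qquad d^{-C}\le\nu_u/f_u\le d^C.
\end{equation}

A {\it history\/} starts from a box $R_0$ of dimension $t_0\in[t_*,2t_*]$. At each step it adds a piece $S_j$ for $R_{j-1}$, and $R_j$ is their hull. It stops when the dimension reaches $T$. We require the regular pieces to appear in order of birth time (defined as for chains), with ties broken lexicographically. The {\it weight\/} of a sequence of pieces is $\prod_jP(S_j)$.

The {\it main part\/} of a history ends at dimension $t_1=T-t_*$, or at $t_1=T-t_*-1$ if a regular step would jump over $T-t_*$. A defect that jumps from $t$ over $T-t_*$ is cut there: of the bound $(\eta f_t)^n$ in Lemma~\ref{merge}(3), we charge $(\eta f_t)^{t_1-t}$ to the main part and the rest to the continuation. Let $W=W(R_0,t_1)$ be the total weight of the main parts. About defects we will use only that those adding $n$ layers at dimension $t$ have total weight at most $(\eta f_t)^n$.

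\begin{lemma}\label{history}
We have $\displaystyle\bP_p(\Span)\lesssim m^dp^{k+1}N\cdot\max_{R_0,t_1}\Big(W\Big/\prod_{u=t_0}^{t_1-1}\nu_u\Big)$.
\end{lemma}

\begin{proof}
Regard the initially occupied sites as boxes, and repeatedly replace two boxes at distance at most $2$ by their hull. At all times the boxes are internally spanned by disjoint sets. If the process stops, their union cannot grow. So, on $\Span$, a box of dimension at least $T$ appears. The first one has dimension at most $2T<m/2$, and may be viewed as a subset of $\bZ^d$.

Follow its ancestry backwards, always choosing a parent of larger dimension. Let $R_0$ be the earliest box on this line with dimension at least $t_*$; then $\dim R_0\le2t_*$. We now absorb the boxes that were merged into the line after $R_0$, in a new order. While the dimension is below $T$, one of them is a piece for the current box, namely the first one in the old order that it does not contain. Take a regular piece if there is one, choosing the earliest born and then the lexicographically first. Otherwise take a defect.

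A site that is eventually absorbed as a regular piece stays at distance $2$ from its birth until then. So this procedure yields a history, whose boxes $R_0,S_1,S_2,\dots$ are internally spanned by disjoint sets. We apply the van den Berg--Kesten inequality and sum over histories. By Lemma~\ref{merge}, the choice of $R_0$ contributes at most $m^dp\prod_{u<t_0}\kappa f_u$, and the continuation after the main part contributes at most $\prod_{u=t_1}^{T-1}2\kappa f_u$. As $t_*\log d=o(k)$, the claim follows from (\ref{nu}).
\end{proof}

\begin{lemma}\label{small}
If $L\le\sqrt d\log^2d$, then $W\lesssim\prod_{u=t_0}^{t_1-1}\nu_u$.
\end{lemma}

\begin{proof}
{\it Step 1: discarding atypical histories.} Record the directions of the layers as a word of length $t_1$, whose first $t_0$ letters are a fixed spelling of $R_0$. There are at most $(4d)^T$ ways to choose the word and its division into regular steps and defects. Given these, a regular step at dimension $u$ has total weight at most $4p\bar V_ue^{-\delta_u}$, and each layer of a defect contributes at most $\eta f_u$.

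By (\ref{nu}), we may therefore discard histories with more than $J=Ld^{0.06}$ defect layers, and those in which the sum of $\delta_u$ over the regular steps exceeds $Ck\log d$. As $\delta$ is $1$-Lipschitz, the remaining ones have $\max\delta_u\le C(J+\sqrt{k\log d})$ on $[t_0,t_1]$. So the deficits at defect layers add up to $o(k)$, and $\cD\le C_0k\log d$. By Lemma~\ref{regular}, the total variation of $\delta$ is $o(k)$. Hence the sum of $\delta_u$ over the regular steps is $\cD+o(k)$.

\medskip\noindent{\it Step 2: blocks.} Let $K=\lceil Ld^{0.1}\rceil$. Group consecutive regular steps into {\it blocks\/} of $K$ steps, on each of which $\bar b_u$ is constant. We can do this leaving out $O(K(J+L))=o(k/\log d)$ steps. There are $e^{o(k)}$ layouts of blocks, other steps and defects, and we fix one. The order of the sites in a block is determined by their set and by the past, so it is enough to count sets.

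Consider a block that takes $R$ to $R'$ and adds $n_i$ layers in direction $i$. Let $b$ be its value of $\bar b_u$, and let $H=\sum|h_{b_u}-h_b|$, summed over its layers. We claim that the number of possible sets is at most
\begin{equation}\label{block}
\frac{(2K)!}{(2b^2\lambda_b)^K}\,\prod_{j<K}\big(|R|q_b^{-j}\big)\cdot\prod_in_i!\cdot e^{CKH+o(K)}.
\end{equation}

Pair the $2K$ layers according to the sites that add them, and fix the pairing. A pair determines the coordinates of its site in one or two directions, which we call the site's {\it own}. Let $r_{\rm own}$ be the product of the sides of $R$ in these directions. We now allow layers to be added in any order, by adjoining their coordinates to the factors of a product set, which is initially $R$. Call a site {\it ready\/} when its coordinates in all but its own directions belong to these factors. Repeatedly adjoin the pair of an unused site that became ready first, breaking ties uniformly. This never gets stuck, because the first unused site in the true order is ready.

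Given the order of the pairs, let $v_j$ be the volume after $j$ pairs, and let $v_{-1}=0$. At most $(v_s-v_{s-1})/r_{\rm own}$ sites with a given pair become ready at time $s$. By (\ref{PS}), the number of sets with our pairing is at most the sum, over the $K!$ orders, of $\Pi(0;v_0,\dots,v_{K-1})/\prod r_{\rm own}$. In every order, $v_j\le e^H|R|q_b^{-j}$. So by Lemma~\ref{parking},
$$
\Pi(0;v_0,\dots,v_{K-1})\le e^{KH+o(K)}\lambda_b^{-K}\prod_{j<K}\big(|R|q_b^{-j}\big).
$$
If $s$ pairs lie on a single face, then $\prod r_{\rm own}^{-1}\le b^{s-2K}\prod_i\max(1,b/r_i)^{n_i}$. The levels in direction $i$ are $r_i,\dots,r_i+n_i-1$, so
$$
\prod_i\max(1,b/r_i)^{n_i}\le\prod_in_i!\prod_u\max(1,b/b_u)\le e^{2bH}\prod_in_i!.
$$
A pair on a single face consists of consecutive layers, so there are at most $2K$ candidates for such pairs. The sum of $b^s$ over pairings is thus at most
$$
\sum_s\binom{2K}sb^s(2K-2s-1)!!\le(2K-1)!!\,(1+eb/K)^{2K}=(2K-1)!!\,e^{o(K)}.
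$$
As $K!\,(2K-1)!!=(2K)!/2^K$ and $b\le K$, this proves (\ref{block}).

Given $R$ and $(n_i)$, there are at most $4^K$ boxes $R'$, and the number of words for the block is $(2K)!/\prod n_i!$. For each of these words, the volume after $j$ steps is within a factor $e^H$ of $|R|q_b^{-j}$. By Lemma~\ref{regular}, the sum of $KH$ over the blocks is $O(K\sqrt{k\log d})=o(k)$. In particular, rearranging letters within blocks changes $\cD$ by $o(k)$. We conclude that
\begin{equation}\label{reduce}
W\lesssim\prod_{u=t_0}^{t_1-1}\Big(p\,\bar V_{u-1/2}\frac{2d^2}{\bar b_u^{\,2}\lambda_{\bar b_u}}\Big)^{1/2}\cdot\max\,\bE\big[e^{-\cD}\,\Gamma;\ \cD\le2C_0k\log d\big],
\end{equation}
apart from the discarded histories. Here the maximum is over layouts, the letters after $t_0$ are uniform, and $\Gamma$ is the product of $\prod_in_i!^2$ over the blocks.

\medskip\noindent{\it Step 3: removing $\Gamma$.} By Lemma~\ref{regular} and the bound on $L$, only $o(k/\log d)$ letters have $|b_u-\bar b_u|\ge\log^5d$. Each direction has at most $3\log^5d$ of the other letters in a block. Therefore $\Gamma\lesssim(\log d)^{11Y}$, where $Y$ counts the positions whose letter occurs among the $2K$ preceding ones. For fixed $\eps>0$,
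$$
\bE(\log d)^{11Y/\eps}\le\big(1+2Kd^{-1}(\log d)^{11/\eps}\big)^T=e^{o(k)}.
$$
By H\"older's inequality and Lemma~\ref{wordsum}, the expectation in (\ref{reduce}) is $\lesssim\prod_{t<k}\chi(a(2t))^{1-\eps}$. Since $\prod_{t<k}\chi(a(2t))\ge e^{-Ck}$, we may let $\eps\to0$. The lemma now follows from (\ref{match}).
\end{proof}

\begin{lemma}\label{large}
If $L\ge\sqrt d\log^2d$, then $W\lesssim\prod_{u=t_0}^{t_1-1}\nu_u$.
\end{lemma}

\begin{proof}
{\it Step 1: short sides.} All boxes in the main part have mean side $a\ge c\sqrt d$. For such a box put
$$
s_i=(1-r_i/a)_+,\qquad\Delta=\sum_is_i^2,\qquad G=a^{d-1}e^{-\Delta/4}.
$$
From $\log r\le r-1-\frac12(1-r)_+^2$ we get, for any set $E$ of directions,
\begin{equation}\label{amgm}
\prod_{i\notin E}r_i\le a^{d-|E|}\exp\Big(2\sum_{i\in E}s_i-\Delta/2\Big).
\end{equation}
Also $\sum_ie^{2s_i}\le d(1+7\sqrt{\Delta/d})$, and $(1+7\sqrt{\Delta/d})^2\le e^{\Delta/4+C/d}$.

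Adding a layer in direction $i$ amounts to raising $a$ by $1/d$ and then raising $r_i$ by $1$. This changes $\Delta$ and each $s_j$ by $O(1/a)$. Since $\partial\Delta/\partial a\le2d/a$, it increases $G$. Let $\Delta_u$ and $s^{(u)}$ be the values of $\Delta$ and $s_i$ just after the $u$th layer is added, in direction $i$. The quantity $a\Delta=\sum_j(a-r_j)_+^2/a$ first rises by at most $2\sqrt{\Delta_u/d}+2/d$, and then falls by at least $2s^{(u)}$. Initially it is at most $d+t_0=o(k)$. So, along any main part,
\begin{equation}\label{short}
\sum_us^{(u)}\le\sum_u\sqrt{\Delta_u/d}+o(k).
\end{equation}

\medskip\noindent{\it Step 2: children.} Fix $\eps>0$. Divide $[t_0,t_1]$ into $O(\log^2d)$ {\it epochs}, in each of which $a$ changes by a factor $1+O(1/\log d)$. In each epoch fix one value $x$ of $d/a$, take $v=v(x)$ from Lemma~\ref{trees}, and define $y,\psi_1,\psi_2$ accordingly. Then $v$ and $y$ are bounded, and $\psi_i\asymp(1+x)^{-2}$.

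The {\it children\/} of a step, or of $R_0$, are the regular pieces of the main part that are born there. A main part is determined by its defects, their positions, and all the sets of children. Indeed, each regular step takes the first of the children that are waiting. Waiting children use disjoint faces, since otherwise absorbing one would bring another closer than distance $2$. In particular, at most $2d$ of them wait at any time.

Give a child that uses $i$ faces the {\it value\/} $\psi_i/G$, evaluated at the box where it is born. Each child of a step either uses a face that the step advanced, or has a coordinate in a layer that the step added. Let this face or layer have direction $j$, and put $\alpha=(1+o(1))e^{2s_j}$. By (\ref{amgm}) and the two inequalities after it, the numbers of candidates that use one and two faces are at most
$$
\alpha G\ \text{ and }\ 2x\alpha G\quad\text{for a face},\qquad2x\alpha G\ \text{ and }\ 2x^2\alpha G\quad\text{for a layer}.
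$$
By (\ref{psi}), the candidates have total value at most $\alpha v$ for a face, and $\alpha y/2$ for a layer. At most one child uses a given face. So the sum, over all possible sets of children, of the product of their values is at most
$$
\prod_{\rm faces}(1+\alpha v)\prod_{\rm layers}e^{\alpha y/2}.
$$
For a defect that adds $n$ layers this is at most $C^n$. For $R_0$, assigning each child to a face that it uses gives the bound $C^d$. For a regular step that uses $i$ faces and ends at dimension $u$, the bound is, by (\ref{psi}), at most
\begin{equation}\label{children}
\frac{\psi_i}{\zeta(x,v)}\exp\big(C(s^{(u-1)}+s^{(u)})+o(1)\big).
\end{equation}

\medskip\noindent{\it Step 3: summation.} Write the weight $p$ of each regular piece as its value times $pG/\psi_i$. In the second factor we replace the box at birth by the box produced by the piece's own step. This can only increase $G$. It changes $\psi_i$ by a bounded factor for each change of epoch during the wait, at a total cost $\exp(O(d\log^2d))=e^{o(k)}$.

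Next, divide the product of the values in each set of children by the corresponding bound in Step 2. These normalized weights have sum at most $1$ at every step, given the past. Apart from them, a regular step is left with the factor
$$
\frac{p\,a^{d-1}}{\zeta(x,v)}\exp\big(-\Delta_u/4+C(s^{(u-1)}+s^{(u)})+o(1)\big).
$$
We apply (\ref{short}) to each main part. For a regular step, $-\Delta_u/4+C\sqrt{\Delta_{u-1}/d}+C\sqrt{\Delta_u/d}\le o(1)$, and for a defect layer $\sqrt{\Delta_u/d}\le1$. Thus each regular step contributes at most $(1+o(1))e^\eps pa^{d-1}/\zeta(d/a)$, and the defects that add $n$ layers at dimension $t$ contribute at most $(C\eta f_t)^n$ in total.

Finally, $a(u)^{d-1}\le e^{Cd/a(u)^2}\bar V_u/a(u)$, and $\sum_{u\ge t_0}d/a(u)^2\le Cd^2L^{-1}\log^2d=o(k)$. Also $\prod_u\chi(a(u))\approx1$, and shifting the index of $\bar V$ by a bounded amount in every factor costs only $\bar V_T^{\,C}=e^{o(k)}$. Summing over the choice between a regular step and a defect at each step, and using (\ref{nu}), we obtain
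$$
W\lesssim e^{\eps k}(1+d^C\eta)^T\prod_{u=t_0}^{t_1-1}\nu_u.
$$
As $\eps$ is arbitrary, the proof is complete.
\end{proof}

\section{Proofs of main theorems}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $0<\eps<1/2$. By Lemmas~\ref{history}--\ref{large} and Lemma~\ref{scale}, on $\bZ_m^d$ we have
$$
\bP_{(1-\eps)p_*}(\Span)\lesssim(1-\eps)^k,
$$
which tends to $0$. The grid is a spanning subgraph of $\bZ_m^d$, so this bound and Lemma~\ref{super} hold for both graphs. Hence the transition is sharp and $p_c\sim p_*$.

If $L$ is bounded, then $p_*$ is the right side of (\ref{mainA}). If $L\to\infty$, then $\ell(L)/(L-1)\to0$, and the average of $\log a$ over $[1,L]$ is $\log L-1+o(1)$. The averages of $\phi(d/a^2)$ and $\log\zeta(d/a)$ over $[1,L]$ differ by $o(1)$ from those over $[0,L]$, because $\phi$ is bounded and $\zeta(x)\asymp(1+x)^{-2}$. This gives (\ref{mainB}).
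\end{proof}

\begin{proof}[Proof of Theorem~\ref{closed}]
The three ranges are $L\gg d$, $\sqrt d\ll L\ll d$ and $1\ll L\ll\sqrt d$. By Lemma~\ref{urn}, the integral of $\phi$ in (\ref{mainB}) tends to $0$ in the first two and to $2$ in the third. By Lemma~\ref{trees}, the integral of $\log\zeta$ tends to $0$ in the first, and is $\log(L^2/(4e^3d^2))+o(1)$ in the other two.

If $L\gg\sqrt d$, then $d\,\ell(L)=d\log L+o(1)$. By Stirling's formula, the left side of (\ref{L}) is $L-\log(\sqrt{2\pi}L)+O(1/L)$. Dropping the error changes $L$ by $O(1/L)$, and so changes $d\log L$ by $o(1)$. The last claim follows, as $L=2d^{-1}\log m+O(\log\log m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{product}]
As in \cite{GS}, we project onto the cycles. Let $H=K_n^j$, and mark $z\in\bZ_m^d$ if $\{z\}\times H$ contains an initially occupied site. When $p\asymp n^{-j}p_*$, the marks have density $(1+o(1))n^jp$. If a set $X\subset\bZ_m^d$ cannot grow, then neither can $X\times H$. So spanning requires that the marks span $\bZ_m^d$, and the lower bound follows from Theorem~\ref{main}.

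Conversely, suppose that $R\times H$ is occupied for a box $R$, and that $(z,w)$ is occupied with $\dist(z,R)\le2$. Let $R'$ be the hull of $R$ and $z$. Then $R'\times\{w\}$ fills. For $w'$ adjacent to $w$, each site of the connected set $R'\times\{w'\}$ then needs only one more occupied neighbor, and $R\times\{w'\}$ is occupied. So this set fills too, and eventually all of $R'\times H$ does.

Thus the construction of Section~\ref{suff}, applied to the marks, spans the product as soon as the copy of $H$ at the root of the chain is occupied. Two sites that differ in all $j$ coordinates span $H$. An additional independent configuration of density $\eps n^{-j}p_*$ supplies them with probability at least $cp_*^2$. This is $e^{-o(k)}$, because $\log(1/p_*)=O(d\log L)$ and $L\to\infty$. Each slab therefore still succeeds with probability $e^{-o(k)}$, and the proof of Lemma~\ref{super} applies.
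\end{proof}

\end{document}
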